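\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[thm]
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\lam}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[Discrete fractional Radon transforms]{Discrete fractional Radon transforms for arbitrary systems of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all exponents, endpoints included, for which the discrete fractional Radon transform along the graph of a system of integral quadratic forms maps $\ell^p$ to $\ell^q$. There is no restriction on the dimension, the number of forms, their ranks and signatures, or the order $0<\lam<1$ of the kernel. The answer is a finite list of linear inequalities coming from pairs of rational subspaces. Special cases are the full range expected in Pierce's theorem on paraboloids and her conjecture for the discrete Heisenberg groups. The proof uses tangent spaces of finite sets, the determinant method, and entropy.
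\end{abstract}

\maketitle

\section{Introduction}
The Hardy--Littlewood--Sobolev inequality passes from $\mathbb{R}^k$ to $\Z^k$ by a comparison of sums with integrals. When the summation runs over a curved polynomial surface, as in the discrete fractional Radon transform
\[ I^P_\lam f(n)=\sum_{m\in\Z^k\setminus\{0\}}\frac{f(n-P(m))}{|m|^{k\lam}},\qquad 0<\lam<1, \]
such a comparison misses the true exponents. The cases $P(m)=m^2$ and $P(m)=(m,m^2)$ were settled through the work of Stein and Wainger \cite{SW2}, \cite{SW3}, Oberlin \cite{Obe}, and Ionescu and Wainger \cite{IW}. Pierce \cite{Pie} took $P(m)=(m,Q(m))$, with $Q$ a positive definite integral quadratic form in $k$ variables. She proved that the operator maps $\ell^p$ to $\ell^q$ exactly when
\beq\label{pierce}
\frac1q\le \frac1p-\frac{k}{k+2}(1-\lam),\qquad \frac1q<\lam,\qquad \frac1p>1-\lam,
\eeq
provided that $k\le2$ or $\lam>k/(2k+2)$. In \cite{PieH} she conjectured the same range on the discrete Heisenberg groups, and proved it on the first Heisenberg group with strict inequality in the first condition.

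Kim \cite{Kim} treated the hyperbolic paraboloid in $\Z^3$, again with strict inequality. Following work of Han, Kova\v{c}, Lacey, Madrid and Yang \cite{HKLMY}, Dasu, Demeter and Langowski \cite{DDL} found the sharp $\ell^p\to\ell^{p'}$ bounds for finite averages along $(m,m_1^2+\cdots+m_k^2)$, with a loss of $N^\ep$ at the critical exponent. For that particular form, the range (\ref{pierce}) can be deduced from their theorem for all $\lam$ by standard interpolation. For curves, see the work of Glidewell \cite{Gli} on the moment curve, and that of Huang and Yu \cite{HY1}, \cite{HY2}, who obtain the full range for $P(m)=m^s$ (using, for $s\ge4$, a representation estimate of Davidson and Wooley).

\subsection{The main theorem}
Let $Q=(Q_1,\dots,Q_r)$ be any system of quadratic forms in $k$ variables with integer coefficients, and let $\omega:\Z^k\times\Z^k\to\Z^r$ be any bilinear map. For finitely supported $f:\Z^{k+r}\to\C$ define
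\[ J_\lam f(n,t)=\sum_{m\in\Z^k\setminus\{0\}}\frac{f(n-m,\;t-Q(m)-\omega(n,m))}{|m|^{k\lam}}. \]
The kernel is positive, so the choice of norm $|m|$ is immaterial. The operator of \cite{Pie} has $r=1$, $\omega=0$, and that of \cite{PieH} has $r=1$, $Q=0$ and $\omega$ symplectic. Consider the bilinear map
\[ B(x,y)=Q(y-x)-Q(x)-Q(y)-\omega(y,x). \]
For subspaces $U,V\subset\Q^k$, let $B(U,V)\subset\Q^r$ be the span of its values on $U\times V$, and put
\[ \ga=\ga(p,q)=\max_{U,V\subset\Q^k}\Big\{\frac{\dim U}{p'}+\frac{\dim V}{q}-2\Big(\frac1p-\frac1q\Big)\dim B(U,V)\Big\}. \]

\begin{thm}\label{main}
Let $k,r\ge1$, $0<\lam<1$ and $1\le p,q\le\infty$. Then $J_\lam$ is bounded from $\ell^p(\Z^{k+r})$ to $\ell^q(\Z^{k+r})$ if and only if
\begin{enumerate}
\item[(i)] $\ga(p,q)\le k\lam$,
\item[(ii)] $1/q<\lam$ and $1/p>1-\lam$.
\end{enumerate}
\end{thm}

\begin{cor}
Let $r=1$ and let $B$ have rank $\rho\ge1$. Then $J_\lam$ is bounded from $\ell^p$ to $\ell^q$ if and only if \emph{(\ref{pierce})} holds and
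\[ \frac{k}{p'}+\frac{k-\rho}{q}\le k\lam,\qquad \frac{k-\rho}{p'}+\frac kq\le k\lam. \]
In particular, for every $k$ and every $0<\lam<1$, \emph{(\ref{pierce})} is the exact range for all nondegenerate quadratic forms, and for the Heisenberg groups.
\end{cor}

Indeed, $B(U,V)=0$ forces $\dim U+\dim V\le2k-\rho$, and the extreme pairs of dimensions $(k,k-\rho)$ and $(k-\rho,k)$ both occur. All remaining pairs are dominated by $U=V=\Q^k$.

We also find the exact order of the norm of the truncated operator
\[ T_Nf(n,t)=\sum_{|m|\le N}f(n-m,\;t-Q(m)-\omega(n,m)). \]

\begin{thm}\label{avg}
For $1\le p\le q\le\infty$ and $N\ge1$ we have $\|T_N\|_{\ell^p\to\ell^q}\asymp N^{\ga(p,q)}$, with constants independent of $N$.
\end{thm}

Only rational subspaces enter these statements. This may be compared with the Euclidean problem in higher codimension, where the best possible estimates are governed by a curvature condition of Gressman \cite{Gre}. We make no claim about forms of degree three or more.

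\subsection{Outline of the proof}
Both theorems reduce to bounding the size of a finite subset $S$ of a nilpotent group in terms of the sizes of two projections. The analogous question for the dimension of a variety is easy. If the fibers of the two projections have tangent spaces $U$ and $V$, then Lie brackets supply $\dim B(U,V)$ further tangent directions. This is the point of view of Tao and Wright \cite{TW} in the Euclidean setting.

We give a finite set a tangent space in each degree $D$, using the polynomials of degree at most $D$ that vanish on it. These spaces are rational, and for most $D$ the bracket argument applies to them. By the determinant method, their dimensions control the entropy of $S$ modulo a typical prime. We then impose congruences one prime at a time, alternating between the two projections. The directions in $B(U,V)$ are counted at both kinds of step, which explains the factor $2$ in $\ga$. The result is the required bound with a loss of $N^{o(1)}$.

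To remove the loss, we show that a nearly extremal set has a large intersection with a coset of a rational subgroup. Inside such a coset, a random congruence reduces the problem to a scale that depends only on the density of the set.

Several ingredients have well-known sources. Differentiating a vanishing polynomial is the device used by Guth and Katz \cite{GK} for joints, and studying a set through its equations of successive degrees is in the spirit of Walsh \cite{Wal2}. The determinant argument is a simple case of the method of Bombieri and Pila \cite{BP}, Heath-Brown \cite{HB} and Salberger \cite{Sal}. Walsh \cite{Wal1} showed that sets poorly distributed modulo many primes are algebraic. Conditioning on congruences and rescaling is familiar from Wooley's efficient congruencing \cite{Woo}. The shape of our main proposition, and the way it is summed, follow Huang and Yu \cite{HY1}.

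\subsection{Outline of the paper}
Section \ref{prelim} sets up the geometry. Section \ref{reduction} states the main proposition and deduces the upper bounds in both theorems. Tangent spaces are studied in Section \ref{tangent}, and the passage between scales in Section \ref{scales}. Section \ref{inverse} describes nearly extremal sets, and Section \ref{removal} proves the main proposition. The examples giving necessity are in the appendix, Section \ref{nec}.

\section{Preliminaries}\label{prelim}
\subsection{Notation}
We use the supremum norm on vectors. The letter $A$ denotes a constant that may change from line to line. It and all implied constants may depend on $k,r,B,p,q,\lam$. Put
\[ d=2k+r,\qquad a=1/p,\qquad b=1/q',\qquad \sigma=a+b-1. \]
Unless stated otherwise we assume $1<p<q<\infty$, so that $1-a$, $1-b$ and $\sigma$ are positive. For a triple $\ft=(u,v,z)$ write $|\ft|=u+v+2z$ and
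\[ \ga(\ft)=(1-a)u+(1-b)v-2\sigma z=|\ft|-a(u+2z)-b(v+2z). \]
An integer triple is \emph{admissible} if there are $U,V\subset\Q^k$ of dimensions $u,v$ with $\dim B(U,V)\le z$. It is \emph{extremal} if also $\ga(\ft)=\ga$. There are finitely many extremal triples, and $\ga>0$. If $\ft$ is extremal and $U,V,Z$ are rational subspaces of dimensions $u,v,z$ with $B(U,V)\subset Z$, then maximality gives
\beq\label{closed}
Z=B(U,V),\qquad U=\{\xi:B(\xi,V)\subset Z\},\qquad V=\{\eta:B(U,\eta)\subset Z\}.
\eeq

\subsection{The incidence group}
Change variables by $(x,s)\mapsto(x,s+Q(x))$ in the input and by $(y,t)\mapsto(y,t-Q(y)-\omega(y,y))$ in the output. Our operators become
\beq\label{model}
J_\lam f(y,t)=\sum_{x\ne y}\frac{f(x,t-B(x,y))}{|x-y|^{k\lam}},\qquad T_Nf(y,t)=\sum_{|x-y|\le N}f(x,t-B(x,y)).
\eeq
Give $G=\Z^k\times\Z^k\times\Z^r$, and likewise $\Q^d$, the group law
\[ (x,y,s)(\xi,\eta,\zeta)=(x+\xi,\;y+\eta,\;s+\zeta-B(\xi,y)). \]
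For $g=(x,y,s)$ let $\pi_1g=(x,s)$ and $\pi_2g=(y,s+B(x,y))$. The fibers of $\pi_1$ and $\pi_2$ are the left cosets of $\{(0,\eta,0)\}$ and $\{(\xi,0,0)\}$, respectively. For $N\ge1$ and nonempty finite $S\subset G$ set
\[ G_N=\{g\in G:|x|,|y|\le N,\ |s|\le N^2\},\qquad \Phi(S)=\frac{|S|}{|\pi_1S|^a|\pi_2S|^b}. \]
Note that $\Phi(S')\ge\Phi(S)|S'|/|S|$ for nonempty $S'\subset S$.

The quadratic map $(x,y,s)\mapsto(y,x,s+B(x,y))$ is an isomorphism onto the group attached to $(y,x)\mapsto-B(x,y)$. It exchanges the two projections and sends $G_N$ into $G_{AN}$. We call it \emph{the symmetry}.

We will use the vector fields
\[ \sX_\xi=\xi\cdot\partial_x-B(\xi,y)\cdot\partial_s,\qquad \sY_\eta=\eta\cdot\partial_y,\qquad \sZ_\zeta=\zeta\cdot\partial_s. \]
They are left invariant when $\xi,\eta,\zeta$ are constant. For vector-valued functions $\xi,\eta,\zeta$,
\beq\label{bracket}
[\sX_\xi,\sY_\eta]=\sZ_{B(\xi,\eta)}+\sY_{\sX_\xi\eta}-\sX_{\sY_\eta\xi},\qquad
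[\sX_\xi,\sZ_\zeta]=\sZ_{\sX_\xi\zeta}-\sX_{\sZ_\zeta\xi}.
\eeq

A \emph{flat of type} $\ft=(u,v,z)$ is a left coset $C=g_0(U\times V\times Z)$, where $g_0\in G$ and $U,V,Z$ are rational subspaces of dimensions $u,v,z$ with $B(U,V)\subset Z$. Thus $C$ is the affine space
\beq\label{flat}
\{(x_0+\xi,\;y_0+\eta,\;s_0+\zeta-B(\xi,y_0)):\xi\in U,\ \eta\in V,\ \zeta\in Z\}.
\eeq
An affine space of dimension $e$ has $O(X^e)$ integer points of norm at most $X\ge1$. Hence, uniformly in $C$,
\beq\label{flatcount}
|C\cap G_N|\ll N^{|\ft|},\qquad |\pi_1(C\cap G_N)|\ll N^{u+2z},\qquad |\pi_2(C\cap G_N)|\ll N^{v+2z},
\eeq
and the fibers of $\pi_1,\pi_2$ in $C\cap G_N$ have $O(N^v)$ and $O(N^u)$ points, respectively.

For positive integers $M,M'$, a \emph{cell} is a left coset of the subgroup
\[ \Gamma(M,M')=M\Z^k\times M'\Z^k\times MM'\Z^r. \]
The cell $g\Gamma(M,1)$ carries the same information as $\pi_1g\bmod M$, and $g\Gamma(1,M')$ the same as $\pi_2g\bmod M'$. Given $\pi_2g$, the cell $g\Gamma(M,M')$ carries the same information as $x\bmod M$. Given $\pi_1g$, it carries the same information as $y\bmod M'$.

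To \emph{rescale} a cell containing $g_0$, multiply on the left by $g_0^{-1}$ and divide the three coordinates by $M,M',MM'$. This affine map takes the cell onto $G$. It respects both families of fibers, so it preserves $\Phi$, and it takes flats to flats of the same type. If $g_0\in G_N$, the part of the cell in $G_N$ is carried into $G_{N'}$ whenever $N'\ge AN/\min(M,M')$.

\subsection{Points on varieties}
The degree of a complex algebraic set is the sum of the degrees of its irreducible components. B\'ezout's inequality states that $\deg(Y\cap Y')\le\deg Y\deg Y'$; see \cite[Example 12.3.1]{Ful}. For any set $Y$ in affine space, let $h_Y(D)$ be the dimension of the space of restrictions to $Y$ of polynomials of degree at most $D$. Chardin \cite{Cha} proved that $h_Y(D)\le\binom{D+w}{w}\deg Y$ if $Y$ is irreducible of dimension $w$ and $D$ is a positive integer.

\begin{lemma}\label{count}
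Let $Y$ be an algebraic set of dimension at most $w$.
\begin{enumerate}
\item[(a)] If $Y\subset\C^k$, its integer points occupy $O(\varpi^w\deg Y)$ classes modulo any prime $\varpi$.
\item[(b)] If $Y\subset\C^d$, there are at most $(3N)^{w+z}\deg Y$ points of $Y\cap G_N$ at which the fiber of $Y$ over $(x,y)$ has local dimension at most $z$.
\end{enumerate}
\end{lemma}

For (a), choose one point $x^0$ of $Y$ in each occupied class. The polynomials $\prod_i(1-(x_i-x_i^0)^{\varpi-1})$, evaluated at the chosen points, give the identity matrix modulo $\varpi$. So the number of classes is at most $h_Y(k\varpi)$, and Chardin's bound applies.

For (b), induct on $w$ and suppose $Y$ irreducible. If some coordinate of $(x,y)$ is nonconstant on $Y$, slice by its at most $3N$ integer values and use B\'ezout's inequality. Otherwise $Y$ is a single fiber, and there is nothing to count unless $\dim Y\le z$. In that case slicing by the coordinates of $s$ gives at most $(3N^2)^{\dim Y}\deg Y$ points, which suffices.

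\section{Reduction to an incidence estimate}\label{reduction}
\subsection{Main proposition}
Write $[x]=\min(x,1/x)$. For an extremal triple $\ft$ define
\[ \Theta_\ft(\alpha,\beta)=N^\ga\alpha^a\beta^b\Big[\frac{\alpha}{N^{u+2z}}\Big]^\delta\Big[\frac{\beta}{N^{v+2z}}\Big]^\delta. \]
We always take $0<\delta\le\sigma/2$. Then $\Theta_\ft$ is a minimum of multiples of the four monomials $\alpha^{a\pm\delta}\beta^{b\pm\delta}$, each of total degree at least one. It is increasing in each variable, and H\"older's inequality gives
\beq\label{super}
\sum_i\Theta_\ft(\alpha_i,\beta_i)\le\Theta_\ft\Big(\sum_i\alpha_i,\sum_i\beta_i\Big).
\eeq

\begin{prop}[Main Proposition]\label{key}
There is $\delta>0$ such that for all $N\ge1$ and all nonempty $S\subset G_N$,
\[ |S|\ll\sum_{\ft\ \mathrm{extremal}}\Theta_\ft(|\pi_1S|,|\pi_2S|). \]
\end{prop}

\subsection{Deduction of the upper bounds}
Let $N$ be an integer and let $E,F\subset\Z^{k+r}$ be finite and nonempty. By (\ref{model}), $\langle T_N1_E,1_F\rangle$ counts the $g\in G$ with $|x-y|\le N$, $\pi_1g\in E$ and $\pi_2g\in F$. Partition these points according to the $x_0\in N\Z^k$ and $s_0\in N^2\Z^r$ for which
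\[ x\in x_0+[0,N)^k,\qquad s+B(x-x_0,x_0)\in s_0+[0,N^2)^r. \]
Left multiplication by $(x_0,x_0,s_0)^{-1}$ moves the corresponding part into $G_{2N}$. The $\pi_1$-images of the parts are disjoint. Their $\pi_2$-images have bounded overlap, since $\pi_2g=(y,t)$ implies $x_0=y+O(N)$ and $s_0=t-B(x_0,y)+O(N^2)$. Proposition \ref{key} and (\ref{super}) therefore give
\beq\label{global}
\langle T_N1_E,1_F\rangle\ll\sum_{\ft\ \mathrm{extremal}}\Theta_\ft(|E|,|F|).
\eeq

Let $f,\psi\ge0$ be finitely supported, with $\|f\|_p=\|\psi\|_{q'}=1$. Arranging their values in decreasing order, we have
\[ f\le\sum_{i\ge0}f_i2^{-ia}1_{E_i},\qquad \psi\le\sum_{j\ge0}\psi_j2^{-jb}1_{F_j}, \]
where $|E_i|=2^i$, $|F_j|=2^j$ and $\sum f_i^p+\sum\psi_j^{q'}\ll1$. The sequences $\tilde f(l)=\sum_i2^{-\delta|i-l|}f_i$ and $\tilde\psi(l)=\sum_j2^{-\delta|j-l|}\psi_j$ have bounded $\ell^p$ and $\ell^{q'}$ norms, respectively. By (\ref{global}),
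\beq\label{dyadic}
\langle T_{2^l}f,\psi\rangle\ll2^{l\ga}\sum_{\ft\ \mathrm{extremal}}\tilde f\big(l(u+2z)\big)\,\tilde\psi\big(l(v+2z)\big).
\eeq
This gives the upper bound in Theorem \ref{avg}.

Next, $J_\lam f\ll\sum_{l\ge0}2^{-lk\lam}T_{2^l}f$. If $\ga<k\lam$, we sum a geometric series. Suppose $\ga=k\lam$ and (ii) holds. Then every extremal triple has $u+2z\ge1$ and $v+2z\ge1$, because $\ga(0,v,0)\le k/q<k\lam$ and $\ga(u,0,0)\le k/p'<k\lam$. Since $1/p+1/q'\ge1$, H\"older's inequality bounds the sum over $l$ of the products $\tilde f\tilde\psi$ in (\ref{dyadic}). Thus $J_\lam$ is bounded.

The remaining exponents are elementary. Condition (i), tested on $U=V=\Q^k$, forces $p<q$. If $p=1$ or $q=\infty$, then (ii) gives boundedness of $J_\lam$ by Minkowski's or H\"older's inequality. In the cases $p=1$, $q=\infty$ and $p=q$, the norm of $T_N$ is $O(N^{k/q})$, $O(N^{k/p'})$ and $O(N^k)$, respectively, and in each case this is $O(N^\ga)$.

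\section{Tangent spaces of finite sets}\label{tangent}
\subsection{Types}
For finite $S\subset G$ and $D\ge1$, let $I_D(S)$ be the space of rational polynomials of degree at most $D$ vanishing on $S$. For $g\in S$ define
\[ W_D(g;S)=\{e\in\Q^d:e\cdot\nabla f(g)=0\text{ for all }f\in I_D(S)\}. \]
Let $w$ be its dimension, and let $u,v$ be the dimensions of
\[ U_g=\{\xi\in\Q^k:\sX_\xi(g)\in W_D(g;S)\},\qquad V_g=\{\eta\in\Q^k:\sY_\eta(g)\in W_D(g;S)\}. \]
Put $\ft_D(g;S)=(u,v,w-u-v)$. For any triple we write $w=u+v+z$, and we order triples by
\[ \ft'\preceq\ft\quad\text{if}\quad u'\le u,\quad v'\le v,\quad w'\le w. \]
Increasing $D$ or shrinking $S$ can only decrease $W_D(g;S)$ and $\ft_D(g;S)$.

We say that $S$ \emph{has type at most $\ft$ in degree $D$} if $\ft_D(g;S)\preceq\ft$ for all $g\in S$. This property passes to subsets and is invariant under rescaling. It is preserved by the symmetry, provided that we exchange $u,v$ and double $D$. A subset of a flat of type $\ft$ has type at most $\ft$ in degree $1$.

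We will often select polynomials from given rational vector spaces so that their gradients are independent on a finite set. If this is possible at each point separately, then a generic choice works at all the points.

\subsection{Stable chains}
\begin{lemma}\label{chain}
Let $\mu\ge2$ and let $S_0\supset S_1\supset\dots\supset S_\mu\ne\emptyset$ be finite subsets of $G$. Suppose that $\ft_{D'}(g;S_i)=\ft=(u,v,z)$ whenever $0\le i<\mu$, $g\in S_{i+1}$ and $D\le D'\le(d+2)\mu D$. Then $\ft$ is admissible, and
\beq\label{growth}
h_{\pi_1S_0}(2\mu D)\ge\frac{\mu^{u+z}}{d!}\,h_{\pi_1S_\mu}(D).
\eeq
\end{lemma}

Choose $f_1,\dots,f_{d-w}\in I_D(S_0)$ with independent gradients on $S_1$. At $g\in S_1$ their gradients have common kernel $W(g)=W_D(g;S_0)$. By comparison of dimensions, all the tangent spaces in the hypothesis equal $W(g)$. Thus
\beq\label{annih}
\nabla f(g)\perp W(g)\qquad\text{if }f\in I_{(d+2)\mu D}(S_i)\text{ and }g\in S_{i+1}.
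\eeq

Fix $g\in S_2$. The matrix of $\xi\mapsto(\sX_\xi f_l)_l$ has polynomial entries of degree at most $D$, and has rank $k-u$ throughout $S_1$. Apply Cramer's rule to a minor of order $k-u$ that is nonzero at $g$. It extends any vector in $U_g$ to a polynomial vector $\xi$ of degree at most $kD$, such that each $\sX_\xi f_l$ is a linear combination of minors of order $k-u+1$. Hence $\sX_\xi f_l\in I_{(k+1)D}(S_1)$. In the same way, any vector in $V_g$ extends to $\eta$ with $\sY_\eta f_l\in I_{(k+1)D}(S_1)$.

By (\ref{annih}), both $\sY_\eta\sX_\xi f_l$ and $\sX_\xi\sY_\eta f_l$ vanish at $g$, so $[\sX_\xi,\sY_\eta](g)\in W(g)$. Consider the map on $W(g)$ that takes the $\sZ$-component in the frame $\sX,\sY,\sZ$. Its kernel has dimension at least $u+v$, and by (\ref{bracket}) its image contains $B(U_g,V_g)$. Therefore $z\ge\dim B(U_g,V_g)$, and $\ft$ is admissible.

We turn to (\ref{growth}). Since $\pi_1W(g)$ has dimension $u+z$, we can choose linear forms $\chi_1,\dots,\chi_w$, of which the first $u+z$ involve only $(x,s)$, so that the Jacobian determinant $\Delta$ of $(f_1,\dots,f_{d-w},\chi_1,\dots,\chi_w)$ has no zero on $S_1$. Let $\partial_jf$ be this determinant with $\chi_j$ replaced by $f$. Then $\partial_j$ is a derivation, it raises degrees by at most $dD$, and $\partial_j\chi_i=\delta_{ij}\Delta$. By (\ref{annih}), $\partial_j f$ vanishes on $S_{i+1}$ for $f\in I_{(d+2)\mu D}(S_i)$. So if $f\in I_{2\mu D}(S_0)$, then $\partial^\alpha f=\partial_1^{\alpha_1}\cdots\partial_w^{\alpha_w}f$ vanishes on $S_\mu$ for every multi-index $\alpha$ of order less than $\mu$.

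Choose $\Sigma\subset S_\mu$ with $|\Sigma|=h_{\pi_1S_\mu}(D)$, together with polynomials $\Lambda_g(x,s)$ of degree at most $D$ such that $\Lambda_g(\pi_1g')=\delta_{gg'}$ for $g,g'\in\Sigma$. Consider
\[ f=\sum_{g\in\Sigma}\Lambda_g^\mu\,R_g\big(\chi_1-\chi_1(g),\dots,\chi_{u+z}-\chi_{u+z}(g)\big),\qquad \deg R_g<\mu. \]
This is a polynomial in $(x,s)$ of degree at most $2\mu D$. Suppose some $R_g\ne0$, and take a term of lowest degree $e$ in it, with exponent $\alpha$ and coefficient $c$. The other summands vanish to order $\mu$ at $g$, so $\partial^\alpha f(g)=c\,\alpha!\,\Delta(g)^e\ne0$. Hence $f$ does not vanish on $\pi_1S_0$. Each $R_g$ ranges over a space of dimension at least $\mu^{u+z}/d!$, and (\ref{growth}) follows.

\subsection{A decomposition}
From now on, $A$ and the implied constants are independent of the parameter $L$.

\begin{prop}\label{decomp}
Let $L$ be a large integer and let $P$ be sufficiently large in terms of $L$. Every finite $S\subset G$ can be partitioned into at most $P^{A/L}$ sets $S'$, each carrying a nonempty list of admissible triples, with the following properties. Here $(\bar u,\bar v,\bar z)$ is the mean of the list of $S'$.
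\begin{enumerate}
\item[(a)] $h_{\pi_1S}(P^{1-1/L})\ge P^{\bar u+\bar z-A/L}$.
\item[(b)] Modulo any prime $\varpi\le2P$, the coordinate $x$ takes at most $P^{\bar u+A/L}$ values on each $\pi_2$-fiber of $S'$, and $y$ takes at most $P^{\bar v+A/L}$ values on each $\pi_1$-fiber.
\item[(c)] If $\ft'$ is in the list, then $S'$ has type at most $\ft'$ in degree $P$. If moreover $S$ has type at most $\ft$ in degree $P^{1/(2L)}$, then $\ft'\preceq\ft$.
\end{enumerate}
\end{prop}

Put $\mu=\lfloor P^{1/L^2}/2\rfloor$, $K=(2\mu)^L$ and $T=L^2\mu$, so that $P^{1/L}/2\le K\le P^{1/L}$. Call $(\ft_{K^j}(g;S'))_{1\le j<L}$ the \emph{profile} of $g$ in $S'$. Starting from the partition $\{S\}$, split every part according to the profiles of its points in that part. Repeat this for $T^*=(3dL+1)T$ rounds.

For a given point, the fewer than $3L$ integers $u_j,v_j,w_j\in[0,d]$ describing its profile are nonincreasing from round to round. A final part is determined by this history, so there are at most $(T^*+1)^{3dL}\le P^{A/L}$ final parts. The profile changes at most $3dL$ times. Hence each final part $S'$ lies at the bottom of a chain
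\[ S\supset S_0\supset S_1\supset\dots\supset S_T\supset S' \]
in which, for every $i<T$, all points of $S_{i+1}$ have one fixed profile $(\ft_j)$ in $S_i$.

Call $j$ \emph{stable} if $1\le j\le L-3$ and $\ft_j=\ft_{j+2}$. By monotonicity, all but $O(1)$ indices are stable. Take the $\ft_j$ with $j$ stable as the list of $S'$. Its mean is $L^{-1}\sum_{1\le j<L}\ft_j+O(1/L)$, and (c) holds by monotonicity.

If $j$ is stable and $jL\le i<(j+1)L$, then Lemma \ref{chain} applies with $D=(2\mu)^i$ to any $\mu+1$ consecutive sets of the chain. So $\ft_j$ is admissible. Moreover, the nondecreasing sequence
\[ h_i=h_{\pi_1S_{T-i\mu}}\big((2\mu)^i\big),\qquad 0\le i\le L(L-1), \]
satisfies $h_{i+1}\ge\mu^{u_j+z_j}h_i/d!$ for these $i$. Multiplying these inequalities gives (a), since factors depending only on $L$ and $d$ are at most $P^{1/L}$.

For (b), a fiber of $\pi_2$ is parametrized affinely by $x\mapsto(x,y,t-B(x,y))$. Let $X\subset\Z^k$ correspond to its intersection with $S'$. The restrictions of the elements of $I_{K^j}(S')$ vanish on $X$, and at each point of $X$ their gradients span a space of dimension at least $k-u_j$. For $1\le i\le k-u_{L-1}$, let $j(i)$ be the least $j$ with $k-u_j\ge i$. A generic choice gives polynomials of degrees at most $K^{j(i)}$ that vanish on $X$ and have independent gradients there. So $X$ lies in an algebraic set of dimension $u_{L-1}$ and degree at most
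\[ \prod_iK^{j(i)}\le K^{k+\sum_j(u_j-u_{L-1})}. \]
Lemma \ref{count}(a) now gives the bound for $x$. The same argument applies to $y$.

\section{Passing between scales}\label{scales}
We write $H$ for Shannon entropy. A \emph{random prime} is chosen uniformly from the primes in $[P,2P]$, independently of everything else. Entropies involving random primes are computed with the primes fixed and then averaged.

\subsection{One prime}
\begin{lemma}\label{local}
Let $L,P$ be as in Proposition \ref{decomp}. Let $g=(x,y,s)$ be uniformly distributed on a set $S\subset G$ whose points have norm at most $\exp(P^{1/(2L)})$, and let $\varpi$ be a random prime. There is a partition of $S$ into at most $P^{A/L}$ sets, with lists of admissible triples satisfying Proposition \ref{decomp}(c), such that
\begin{align*}
H(\pi_1g\bmod\varpi)&\ge(\bar u+\bar z-A/L)\log P,\\
H(x\bmod\varpi\mid\pi_2g)&\le(\bar u+A/L)\log P,\\
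H(y\bmod\varpi\mid\pi_1g)&\le(\bar v+A/L)\log P.
\end{align*}
Here $\bar\ft=(\bar u,\bar v,\bar z)$ is the expected mean of the list of the part containing $g$.
\end{lemma}

For $e\in\pi_1S$, let $m_\varpi(e)$ be the probability that $\pi_1g\equiv e\pmod\varpi$, and put $\iota(e)=\E_\varpi\log(1/m_\varpi(e))$. Then $0\le\iota\le\log|S|$ and $\E\,\iota(\pi_1g)=H(\pi_1g\bmod\varpi)$. Split $S$ into the at most $P^{1/L}$ nonempty sets $S^i$ on which $\lfloor\iota\circ\pi_1\rfloor=i$. We claim that
\beq\label{det}
h:=h_{\pi_1S^i}(P^{1-1/L})\le \exp(i+2).
\eeq

Choose $h$ points of $\pi_1S^i$ and $h$ monomials of degree at most $P^{1-1/L}$ whose evaluation matrix has determinant $\Delta\ne0$. Since $\log h\ll\log P$, we have $\log|\Delta|\ll hP^{1-1/(2L)}$. If the chosen points occupy $h-n_\varpi$ classes modulo $\varpi$, then $\varpi^{n_\varpi}$ divides $\Delta$. There are $\gg P/\log P$ primes in $[P,2P]$, so $\E\,n_\varpi\ll hP^{-1/(2L)}$.

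The probabilities of the occupied classes sum to at most one. By convexity, the sum of $\log(1/m_\varpi(e))$ over the chosen points is therefore at least
\[ (h-n_\varpi)\log(h-n_\varpi)\ge h\log h-n_\varpi(1+\log h). \]
Averaging over $\varpi$ gives $h(i+1)\ge h\log h-h$, which is (\ref{det}).

Now apply Proposition \ref{decomp} to each $S^i$. Part (a) and (\ref{det}) give the first inequality on averaging. Part (b) gives the other two, since conditioning on the part containing $g$ lowers an entropy by at most $(A/L)\log P$. This proves the lemma.

\subsection{Many primes}
Say that $S\subset G_N$ is \emph{$(\ft,c)$-diffuse} if, for every $\ft'\prec\ft$, every subset of $S$ that has type at most $\ft'$ in degree $N^c$ has fewer than $N^{-c}|S|$ elements.

\begin{prop}\label{zoom}
Fix $0<\tau\le1$, and consider a sequence of nonempty sets $S\subset G_N$ with $N\to\infty$. There is a random partition of $S$ into at most $N^{3d\tau}$ sets, each of which can be rescaled into $G_{AN^{1-\tau}}$, such that the part $S'$ containing a uniformly random point of $S$ satisfies
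\beq\label{zoom1}
\log\Phi(S)\le\E\log\Phi(S')+(\tau\ga+o(1))\log N.
\eeq
Suppose in addition that $S$ has type at most $\ft$ in degree $N^{o(1)}$ and is $(\ft,10d\tau)$-diffuse. Then $\ft$ is admissible, and the partition can be chosen so that \emph{(\ref{zoom1})} holds with $\ga(\ft)$ in place of $\ga$ and
\beq\label{zoom2}
\E\log|S'|\le\log|S|-(\tau|\ft|-o(1))\log N.
\eeq
\end{prop}

Taking $\tau=1$ shows at once that, uniformly for nonempty $S\subset G_N$,
\beq\label{lossy}
\Phi(S)\le N^{\ga+o(1)}.
\eeq

To prove the proposition it suffices to obtain errors $O(1/L)$ in place of $o(1)$ for each large fixed $L$, and then let $L$ tend to infinity slowly. Put $P=N^{\tau/L}$ and let $g$ be uniform on $S$. Take independent random primes $\varpi_i,\varpi_i'$, and set
\[ M_i=\varpi_1\cdots\varpi_i,\qquad M_i'=\varpi'_1\cdots\varpi'_i,\qquad c_{i,j}=g\Gamma(M_i,M'_j), \]
\[ \alpha_i=H(x\bmod M_{i+1}\mid\pi_2g,\,x\bmod M_i),\qquad \beta_j=H(y\bmod M'_{j+1}\mid\pi_1g,\,y\bmod M'_j). \]

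Condition on $M_i,M_i'$ and the cell $c_{i,i}$, rescale this cell, and apply Lemma \ref{local}. By the description of cells in Section \ref{prelim}, the three entropies in that lemma average to $H(c_{i+1,i}\mid c_{i,i})$, $\alpha_i$ and $\beta_i$. Let $\bar\ft_i$ be the average of the resulting triples $\bar\ft$. Since $\ga(\ft)=(\sigma+b)u+(1-b)v-2\sigma(u+z)$, we obtain
\[ (\sigma+b)\alpha_i+(1-b)\beta_i-2\sigma H(c_{i+1,i}\mid c_{i,i})\le(\ga(\bar\ft_i)+A/L)\log P. \]
Next condition on $c_{i+1,i}$ and use the symmetry. With another average $\bar\ft_i'$ of admissible triples, this gives
\[ (1-a)\alpha_{i+1}+(\sigma+a)\beta_i-2\sigma H(c_{i+1,i+1}\mid c_{i+1,i})\le(\ga(\bar\ft'_i)+A/L)\log P. \]
Add these inequalities for $0\le i<L$, and write $c=c_{L,L}$. We have $\alpha_0\ll\log P$, $\sum_{i<L}\alpha_i=H(c\mid\pi_2g)$ and $\sum_{i<L}\beta_i=H(c\mid\pi_1g)$. Also $\ga(\bar\ft_i),\ga(\bar\ft_i')\le\ga$. Hence
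\beq\label{sum}
bH(c\mid\pi_2g)+aH(c\mid\pi_1g)-\sigma H(c)\le(\ga+A/L)\tau\log N.
\eeq
Put $\Psi=H(g)-aH(\pi_1g)-bH(\pi_2g)$, and let $\Psi_c$ be the same expression with each entropy conditioned on $c$. By the chain rule the left side of (\ref{sum}) is $\Psi-\Psi_c$. Moreover $\Psi\ge\log\Phi(S)$.

Let $n_i(g)$ be the size of the $\pi_i$-fiber of $S\cap c$ through $g$. Split each $S\cap c$ according to the dyadic ranges of $n_1$ and $n_2$. This is our partition. Since $N^\tau\le M_L,M_L'\le2^LN^\tau$, it has at most $N^{3d\tau}$ parts and they rescale as claimed. We have $|\pi_iS'|\le2|S\cap c|/n_i(g)$, so $\E\log|\pi_iS'|\le H(\pi_ig\mid c)+\log2$. Each cell has $O(\log^2N)$ parts, so
\beq\label{size}
H(g\mid c)-O(\log\log N)\le\E\log|S'|\le H(g\mid c)=\log|S|-H(c).
\eeq
Thus $\Psi_c\le\E\log\Phi(S')+O(\log\log N)$, and (\ref{zoom1}) follows.

Now make the additional assumptions, and consider any one of the $2L$ steps with the earlier primes fixed. By Proposition \ref{decomp}(c), every listed triple is $\preceq\ft$. A part whose list contains some $\ft'\prec\ft$ comes from a subset of $S$ of type at most $\ft'$ in degree $2P$, so it has fewer than $N^{-10d\tau}|S|$ points. All the cells together contain at most $N^{3d\tau}$ parts. So with probability $1-o(1)$ the list consists of copies of $\ft$. It follows that $\ft$ is admissible and that $\bar\ft_i,\bar\ft_i'=\ft+o(1)$. We may therefore use $\ga(\ft)$ in (\ref{sum}). Finally, summing the first inequality of Lemma \ref{local} over the $2L$ steps gives
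\[ H(c)\ge\big((u+z)+(v+z)-A/L\big)\tau\log N. \]
With (\ref{size}), this proves (\ref{zoom2}).

\section{Nearly extremal sets}\label{inverse}
A flat $C$ is \emph{$\eta$-heavy} for $S\subset G_N$ if its type $\ft$ is extremal and
\[ |S\cap C|\ge N^{-\eta}\max(|S|,N^{|\ft|}). \]

\begin{prop}\label{inv}
Let $\ft$ be a triple of nonnegative integers. For every $\eta>0$ there is $\ep>0$ with the following property. If $N\ge1/\ep$, and $S\subset G_N$ has type at most $\ft$ in degree $N^\ep$ and satisfies $\Phi(S)\ge N^{\ga-\ep}$, then $S$ has an $\eta$-heavy flat of type $\preceq\ft$.
\end{prop}

Every set has type at most $(k,k,r)$, and this is the case we will apply. The other cases serve the induction. We fix $\eta_0=1/100$ for the rest of the paper.

\subsection{Separating flats}
\begin{lemma}\label{split}
Let $\Ecal$ be a set of extremal triples, let $N$ be large, and let $S\subset G_N$ be nonempty. One of the following holds.
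\begin{enumerate}
\item[(a)] Some $S'\subset S$ with $|S'|\ge|S|/2$ has no $\eta_0$-heavy flat with type in $\Ecal$.
\item[(b)] There are $\ft\in\Ecal$ and sets $S_i\subset S$, each contained in a flat of type $\ft$, with $|S_i|\ge\frac12N^{|\ft|-\eta_0}$ and $\sum|S_i|\gg|S|$. The sets $\pi_1S_i$ are pairwise disjoint, and so are the sets $\pi_2S_i$.
\end{enumerate}
\end{lemma}

Suppose (a) fails. As long as half of $S$ remains, remove from the remainder its intersection with one of its $\eta_0$-heavy flats with type in $\Ecal$. This stops after at most $2N^{\eta_0}$ steps. Keep only the flats $C_i$ of the type $\ft$ that accounts for the most removed points. These flats are distinct, and at least $N^{|\ft|-\eta_0}$ points were removed with each.

A flat $C$ of extremal type is determined by $\pi_1C$. Indeed, by (\ref{flat}) the affine space $\pi_1C$ determines $U$, $Z$ and the map $B(\cdot,y_0):U\to\Q^r/Z$, and by (\ref{closed}) these determine $y_0+V$. So for $j\ne i$ the set $C_i\cap\pi_1^{-1}(\pi_1C_j)$ is empty or a proper affine subspace of $C_i$. By Lemma \ref{count}(b) it has $O(N^{|\ft|-1})$ points in $G_N$. The symmetry gives the same bound for $\pi_2$. Deleting all these points costs each removed set $O(N^{|\ft|-1+\eta_0})$ elements, and what is left satisfies (b). This proves the lemma.

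\subsection{Reduction to diffuse sets}\label{step1}
We prove Proposition \ref{inv} by induction with respect to $\prec$. Assume it for all $\ft'\prec\ft$, and let $\Ecal$ be the set of extremal triples $\prec\ft$. Choose $0<c\le\eta_0/2$ so that $\ep=2c$ is valid for $\eta=\eta_0/2$ and all $\ft'\prec\ft$.

Call a sequence of sets $S\subset G_N$, with $N\to\infty$, \emph{critical} if $\Phi(S)\ge N^{\ga-o(1)}$ and $S$ has type at most $\ft$ in degree $N^{o(1)}$. By \emph{diffuse} we now mean $(\ft,c)$-diffuse.

\emph{Claim 1. If a critical sequence has, for some fixed $\eta>0$, no $\eta$-heavy flats with type in $\Ecal$, then for large $N$ there are diffuse subsets $S'\subset S$ with $|S'|\ge|S|/2$.}

Apply Lemma \ref{split}. Suppose that (b) holds infinitely often, and put $\theta=1/(a+b)<1$. By (\ref{lossy}), H\"older's inequality and criticality,
\[ |S|\ll\max_i|S_i|^{1-\theta}\sum_i\big(N^{\ga+o(1)}|\pi_1S_i|^a|\pi_2S_i|^b\big)^\theta\le N^{o(1)}\max_i|S_i|^{1-\theta}|S|^\theta. \]
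So some $S_i$ has $|S_i|\ge N^{-o(1)}|S|$, whence $\Phi(S_i)\ge N^{\ga-o(1)}$. This set lies in a flat of type $\prec\ft$. By induction it has an $\eta/2$-heavy flat with type in $\Ecal$. That flat is $\eta$-heavy for $S$, a contradiction.

Thus (a) holds for large $N$. If its set $S'$ were not diffuse, it would have a subset of relative size at least $N^{-c}$ with type at most some $\ft'\prec\ft$ in degree $N^c$. That subset has $\Phi\ge N^{\ga-2c}$, so it has an $\eta_0/2$-heavy flat with type in $\Ecal$. This flat is $\eta_0$-heavy for $S'$, contrary to (a). The claim follows.

\subsection{Diffuse sets are large}
\emph{Claim 2. If a critical sequence is diffuse, then $\ft$ is extremal and $|S|\ge N^{|\ft|-o(1)}$.}

Apply Proposition \ref{zoom} with $\tau=c/(10d)$, and put $N'=AN^{1-\tau}$. By (\ref{lossy}), every part satisfies $\log\Phi(S')\le((1-\tau)\ga+o(1))\log N$. Then (\ref{zoom1}), with $\ga(\ft)$, shows that $\ga(\ft)\ge\ga$. So $\ft$ is extremal.

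The same two inequalities and Markov's inequality show that $\Phi(S')\ge (N')^{\ga-o(1)}$ with probability $1-o(1)$. Since there are at most $N^{3c/10}$ parts, also $|S'|\ge N^{-c/2}|S|$ with probability $1-o(1)$. As $\log|S'|\ge0$, (\ref{zoom2}) lets us choose a part with both properties and with
\[ |S'|\le|S|\,N^{-\tau|\ft|+o(1)}. \]
After rescaling, these parts form a critical sequence in $G_{N'}$. Because $S$ is diffuse, a flat with type in $\Ecal$ contains fewer than $N^{-c}|S|\le N^{-c/2}|S'|$ points of $S'$, so it is not $c/2$-heavy. Claim 1 now gives a diffuse critical sequence of subsets of the rescaled $S'$.

Suppose that $|S|\le N^{|\ft|-\kappa+o(1)}$ along a subsequence, with $\kappa>0$. We have just produced another diffuse critical sequence with the same property and with $\kappa/(1-\tau)$ in place of $\kappa$. After finitely many repetitions $\kappa$ exceeds $|\ft|$, which is impossible for nonempty sets. This proves the claim.

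\subsection{Large diffuse sets concentrate on flats}
\emph{Claim 3. If a critical sequence is diffuse, there are flats $C$ of type $\ft$ with $|S\cap C|\ge N^{-o(1)}|S|$.}

Let $D=N^{o(1)}$ be a degree in which $S$ has type at most $\ft$. By diffuseness, the set $S^*$ of points with $\ft_D(g;S)=\ft$ contains at least half of $S$. Choose $f_1,\dots,f_{d-w}\in I_D(S)$ with independent gradients on $S^*$. By B\'ezout's inequality, their zero set in $\C^d$ has an irreducible component $Y$ of dimension $w$ and degree at most $D^d$ with
\[ |S^*\cap Y|\ge D^{-d}|S|/2\ge N^{w+z-o(1)}. \]
The last step is Claim 2.

At each point $g$ of $Y$ let $U_g,V_g,Z_g$ be the complex kernels of the maps
\[ \xi\mapsto(\sX_\xi f_l)_l,\qquad \eta\mapsto(\sY_\eta f_l)_l,\qquad \zeta\mapsto(\sZ_\zeta f_l)_l. \]
On $S^*\cap Y$ we have $\dim U_g=u$ and $\dim V_g=v$, so $\dim Z_g\le z$. The fiber of $Y$ over $(x,y)$ has local dimension at most $\dim Z_g$. By Lemma \ref{count}(b), at most $N^{w+z-1+o(1)}$ points of $S^*\cap Y$ have $\dim Z_g<z$.

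For each of the three matrices take a minor of largest order that is not identically zero on $Y$. The product of these minors cuts out a subset of $Y$ of dimension at most $w-1$ and degree $N^{o(1)}$. By Lemma \ref{count}(b), this subset also contains at most $N^{w+z-1+o(1)}$ points of $S^*$. We can therefore fix $g\in S^*\cap Y$ outside both exceptional sets.

Near $g$, the set $Y$ is a complex manifold and the three kernels form holomorphic bundles $U,V,Z$ of ranks $u,v,z$. Counting dimensions, its tangent fields are exactly the $\sX_\xi+\sY_\eta+\sZ_\zeta$ with $\xi,\eta,\zeta$ sections of $U,V,Z$. Brackets of tangent fields are tangent, so (\ref{bracket}) gives
\[ B(\xi,\eta),\ \sX_\xi\zeta\in Z,\qquad \sX_\xi\eta\in V,\qquad \sY_\eta\xi,\ \sZ_\zeta\xi\in U. \]
In particular $B(U,V)\subset Z$. At the integer point $g$ the three spaces are defined over $\Q$ and $\ft$ is extremal, so (\ref{closed}) holds there. By semicontinuity of rank it holds near $g$ as well.

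If $\xi'$ is another section of $U$, then for all sections $\eta$ of $V$,
\[ B(\sX_\xi\xi',\eta)=\sX_\xi\big(B(\xi',\eta)\big)-B(\xi',\sX_\xi\eta)\in Z. \]
By (\ref{closed}), $\sX_\xi\xi'\in U$. Thus $U$ is preserved by differentiation in every tangent direction, and so it is constant near $g$. By the symmetry $V$ is constant, and hence so is $Z=B(U,V)$. It follows that $Y$ agrees near $g$ with the coset $g(U_g\times V_g\times Z_g)$. Being irreducible, $Y$ equals this coset. Its rational points form the flat required in Claim 3.

We can now finish the induction. If Proposition \ref{inv} failed for $\ft$ and some $\eta$, there would be a critical sequence with no $\eta$-heavy flats of type $\preceq\ft$. Claim 1 gives diffuse subsets of at least half the size. Claims 2 and 3 give flats of type $\ft$ that are $o(1)$-heavy for them, and so for the original sets. This contradiction proves the proposition.

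\section{Removing the loss}\label{removal}
By Proposition \ref{inv} with $\ft=(k,k,r)$, there is $\ep>0$ such that for all large $N$,
\beq\label{saving}
\Phi(S)\le N^{\ga-\ep}\qquad\text{if $S\subset G_N$ has no $\eta_0$-heavy flat.}
\eeq
We fix this $\ep$.

\subsection{Random moduli}
Let $N$ be large, let $2\le N_0\le N^{1/40}$, and put $M_0=N/N_0$. By the standard lower bound sieve \cite{HR}, the interval $[M_0,2M_0]$ contains $\gg M_0/\log N_0$ integers with no prime factor $\le N_0$. Choose $M,M'$ independently and uniformly among these integers.

\begin{lemma}\label{moduli}
Let $(m,X)$ be $(M,N)$, $(M',N)$ or $(MM',N^2)$. For every real $\theta$, the probability that $|\theta-j/m|\le1/X$ for some integer $j$ not divisible by $m$ is $O(N_0^{-1}\log N_0)$.
\end{lemma}

First take $m=M$. By Dirichlet's theorem there is a reduced fraction $j_0/q_0$ with $q_0\le8M_0$ and $|q_0\theta-j_0|\le1/(8M_0)$. The event in question implies
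\[ |j_0M-q_0j|\le\tfrac14+2q_0/N_0. \]
If $q_0\le N_0/4$, then $j_0M=q_0j$. So $q_0$ divides $M$, which forces $q_0=1$ and $M\mid j$, and the event cannot occur. If $q_0>N_0/4$, then $M$ lies in one of $O(q_0/N_0)$ classes modulo $q_0$. This leaves $O(M_0/N_0)$ values of $M$, as required. The case $m=M'$ is the same.

Now take $m=MM'$. If $M\nmid j$, then $|M'\theta-j/M|\le1/N$, and we use the first case with $M'$ fixed. If $j=Mj'$, then $M'\nmid j'$ and $|\theta-j'/M'|\le1/N$, and we use the second case. This proves the lemma.

\subsection{Subsets of one flat}
\begin{prop}\label{oneflat}
Let $N$ be large, let $C$ be a flat of extremal type $\ft$, and let $S\subset C\cap G_N$ have $|S|\ge\frac12N^{|\ft|-\eta_0}$. If $\delta\le\ep$, then $|S|\ll\Theta_\ft(|\pi_1S|,|\pi_2S|)$, uniformly in $C$.
\end{prop}

Write $|S|=\rho N^{|\ft|}$, $|\pi_1S|=\rho_1N^{u+2z}$ and $|\pi_2S|=\rho_2N^{v+2z}$. By (\ref{flatcount}) and the bounds for the fibers, $\rho\ll\rho_1,\rho_2\ll1$. It suffices to prove
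\beq\label{goal}
\rho\ll\rho^{2\ep}\rho_1^a\rho_2^b.
\eeq
This is trivial if $\rho$ is bounded below, so we may suppose that $N_0=\rho^{-2}$ exceeds a large constant. Also $N_0\le4N^{1/50}$. Choose $M,M'$ as above, and put $n_i(g)=|\pi_i(S\cap g\Gamma(M,M'))|$. We claim that
\beq\label{sample}
\E\sum_{g\in S}n_1(g)\ll\rho_1N_0^{u+2z}|S|,\qquad \E\sum_{g\in S}n_2(g)\ll\rho_2N_0^{v+2z}|S|.
\eeq

By the symmetry we need only prove the first bound. Fix one of the $O(N^v)$ values of $y$ occurring in $S$. The map $(x,s)\mapsto(x,s+B(x,y))$ takes $\pi_1C$ to a translate of $U\times Z$. Follow it by a projection onto $u$ of the first $k$ coordinates and $z$ of the last $r$, chosen to be injective on $U\times Z$. Let $E_y\subset\Z^{u+z}$ be the image of $\pi_1S$, and let $S_y\subset E_y$ correspond to the points of $S$ with middle coordinate $y$.

Put $(m_i,X_i)=(M,N)$ for $i\le u$ and $(m_i,X_i)=(MM',N^2)$ for $u<i\le u+z$. If $g\in S$ has middle coordinate $y$ and $g'\in S$ lies in the same cell, then the images of $\pi_1g$ and $\pi_1g'$ differ by a vector $e$ with $m_i\mid e_i$ and $|e_i|\le AX_i$.

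Take a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-A,A]$ and $\hat\phi$ supported in $[-1,1]$. Define
\[ \nu(e)=\prod_i\frac{m_i}{X_i}\,\phi(e_i/X_i)\,1_{m_i\mid e_i}, \]
and let $\nu_0$ be the same kernel with every $m_i$ replaced by $1$. Then
\[ \sum_{g\in S}n_1(g)\ll N_0^{u+2z}\sum_y\langle\nu*1_{E_y},1_{S_y}\rangle. \]
Poisson summation gives $\hat\nu(\theta)=\prod_i\sum_{j\in\Z}\hat\phi(X_i(\theta_i-j/m_i))$. Each factor is $O(1)$, and keeping only the terms with $m_i\mid j$ gives $\hat\nu_0$. By Lemma \ref{moduli},
\[ \|\E\hat\nu-\hat\nu_0\|_\infty\ll N_0^{-1}\log N_0\ll\rho. \]
Since $\nu_0\ll N^{-(u+2z)}$, Plancherel's theorem yields
\[ \E\langle\nu*1_{E_y},1_{S_y}\rangle\ll\rho_1|S_y|+\rho|E_y|. \]
The sum of the right side over $y$ is $O(\rho_1|S|)$, and (\ref{sample}) follows.

By Markov's inequality we can fix $M,M'$ so that half of $S$ lies in cells with $n_1\ll\rho_1N_0^{u+2z}$ and $n_2\ll\rho_2N_0^{v+2z}$. The set $C\cap G$ is a coset of $(U\times V\times Z)\cap G$, so it meets $M^u(M')^v(MM')^z\asymp M_0^{|\ft|}$ cells. One of the good cells therefore contains a set $S'\subset S$ with
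\[ |S'|\asymp\rho N_0^{|\ft|}=N_0^{|\ft|-1/2}. \]

Rescale $S'$ into $G_{N_1}$, where $N_1=AN_0$. By (\ref{flatcount}), a subset of $G_{N_1}$ with an $\eta_0$-heavy flat has between $N_1^{e-\eta_0}$ and $AN_1^{e+\eta_0}$ elements for some integer $e$. So $S'$ has no such flat, and (\ref{saving}) gives
\[ \rho N_0^{|\ft|}\ll N_0^{\ga-\ep}\big(\rho_1N_0^{u+2z}\big)^a\big(\rho_2N_0^{v+2z}\big)^b=N_0^{|\ft|-\ep}\rho_1^a\rho_2^b. \]
This is (\ref{goal}).

\subsection{Proof of the main proposition}
Take $\delta=\min(\sigma/2,\ep/(4d))$. Proposition \ref{key} is trivial for bounded $N$. For large $N$, apply Lemma \ref{split} with $\Ecal$ the set of all extremal triples.

In case (a), (\ref{saving}) gives $\Phi(S)\le2N^{\ga-\ep}$. This suffices, because each of the two brackets in $\Theta_\ft(|\pi_1S|,|\pi_2S|)$ is $\gg N^{-2d}$. In case (b), Proposition \ref{oneflat} and (\ref{super}) give
\[ |S|\ll\sum_i|S_i|\ll\sum_i\Theta_\ft(|\pi_1S_i|,|\pi_2S_i|)\le\Theta_\ft(|\pi_1S|,|\pi_2S|). \]
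This proves Proposition \ref{key}, and with it the upper bounds in Theorems \ref{main} and \ref{avg}.

\section{Appendix: Necessary conditions}\label{nec}
Here $1\le p,q\le\infty$, and the operators are in the form (\ref{model}).

\subsection{Condition (ii)}
If $f$ is the unit mass at the origin, then $J_\lam f(y,0)=|y|^{-k\lam}$ for $y\ne0$. This lies in $\ell^q$ only if $1/q<\lam$. Also $J_\lam f(0,0)=\sum_{x\ne0}f(x,0)|x|^{-k\lam}$ for every $f$, and this functional is bounded on $\ell^p$ only if $1/p'<\lam$.

\subsection{Condition (i)}
Fix $U,V\subset\Q^k$, not both zero, put $Z=B(U,V)$, and let $\ft=(u,v,z)$ be their dimensions. Let $F$ consist of the integer points $(y,t)\in V\times Z$ with $|y|\le N/2$ and $|t|\le N^2$. Let $E$ consist of the integer points $(x,s)\in U\times Z$ with $|x|\le N/2$ and $|s|\le AN^2$. Then $|E|\asymp N^{u+2z}$ and $|F|\asymp N^{v+2z}$.

If $A$ is large enough, then $(x,t-B(x,y))\in E$ for all $(y,t)\in F$ and all integer $x\in U$ with $|x|\le N/2$. Only a proportion $o(1)$ of these choices have $x=y$. Hence, for large $N$,
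\[ \frac{\langle T_N1_E,1_F\rangle}{|E|^{1/p}|F|^{1/q'}}\gg N^{\ga(\ft)},\qquad \frac{\langle J_\lam1_E,1_F\rangle}{|E|^{1/p}|F|^{1/q'}}\gg N^{\ga(\ft)-k\lam}. \]
Choosing $U,V$ to attain the maximum $\ga$ gives the lower bound in Theorem \ref{avg} and the necessity of (i). This completes the proofs of both theorems.

\begin{thebibliography}{99}
\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.
\bibitem{Cha} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France \textbf{117} (1989), 305--318.
\bibitem{DDL} S. Dasu, C. Demeter and B. Langowski, \emph{Sharp $\ell^p$-improving estimates for the discrete paraboloid}, arXiv:2002.11758.
\bibitem{Ful} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem{Gli} J. Glidewell, \emph{$\ell^p$-improving for discrete fractional integrals and averages on the moment curve}, arXiv:2611.23137.
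\bibitem{Gre} P. T. Gressman, \emph{Local curvature of maximally nondegenerate Radon-like transforms}, arXiv:2303.03325.
\bibitem{GK} L. Guth and N. H. Katz, \emph{Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. \textbf{225} (2010), 2828--2839.
\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.
\bibitem{HKLMY} R. Han, V. Kova\v{c}, M. T. Lacey, J. Madrid and F. Yang, \emph{Improving estimates for discrete polynomial averages}, J. Fourier Anal. Appl. \textbf{26} (2020), Paper No. 42.
\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--595.
\bibitem{HY1} L. Huang and Y. Yu, \emph{Sharp discrete fractional integrals and improving estimates for cubic averages}, arXiv:2612.30128.
\bibitem{HY2} L. Huang and Y. Yu, \emph{Sharp discrete fractional integrals and improving estimates for averages along higher powers}, arXiv:2612.32825.
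\bibitem{IW} A. D. Ionescu and S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. \textbf{19} (2006), 357--383.
\bibitem{Kim} J. Kim, \emph{On discrete fractional integral operators and related Diophantine equations}, arXiv:1106.0203.
\bibitem{Obe} D. M. Oberlin, \emph{Two discrete fractional integrals}, Math. Res. Lett. \textbf{8} (2001), 1--6.
\bibitem{Pie} L. B. Pierce, \emph{Discrete fractional Radon transforms and quadratic forms}, Duke Math. J. \textbf{161} (2012), 69--106; corrected version, arXiv:1005.4049.
\bibitem{PieH} L. B. Pierce, \emph{A note on discrete fractional integral operators on the Heisenberg group}, arXiv:1005.4045.
\bibitem{Sal} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. \textbf{126} (2023), 1092--1133.
\bibitem{SW2} E. M. Stein and S. Wainger, \emph{Discrete analogues in harmonic analysis II: Fractional integration}, J. Anal. Math. \textbf{80} (2000), 335--355.
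\bibitem{SW3} E. M. Stein and S. Wainger, \emph{Two discrete fractional integral operators revisited}, J. Anal. Math. \textbf{87} (2002), 451--479.
\bibitem{TW} T. Tao and J. Wright, \emph{$L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. \textbf{16} (2003), 605--638.
\bibitem{Wal1} M. N. Walsh, \emph{The algebraicity of ill-distributed sets}, Geom. Funct. Anal. \textbf{24} (2014), 959--967.
\bibitem{Wal2} M. N. Walsh, \emph{The polynomial method over varieties}, Invent. Math. \textbf{222} (2020), 469--512.
\bibitem{Woo} T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. \textbf{175} (2012), 1575--1627.
\end{thebibliography}

\end{document}
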